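\documentclass[reqno]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}

\newcommand{\setR}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\xvec}{\vec{\mathrm x}}
\newcommand{\uvec}{\vec{\mathrm u}}
\newcommand{\nrj}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\mathsf{err}}
\newcommand{\bigo}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Amin}{\underline A}
\newcommand{\Amax}{\overline A}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\avg}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}

\title[Variational scheme for flow under a roof]{Global weak solutions for shallow water flow under a roof \\ by a variational Lagrangian scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We consider the isentropic Euler equations on an interval, with an upper bound on the density that depends on position and time. A special case is the shallow water system under a moving roof. The bound is enforced by a pressure which, in general, is only a measure. Our main result is the existence of global entropy solutions for all initial data of finite energy and all adiabatic exponents $\gamma>1$. The solutions are strong limits of a variational Lagrangian scheme under an inverse CFL condition. The central step is a compensated compactness argument for measure-valued fluxes.
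\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the following constrained system for a density $\rho$, a velocity $u$ and a multiplier $\pi$ on an interval $I=[a,b]$:
\begin{align}
\label{eq:system}
\begin{split}
&\partial_t\rho+(\rho u)_x=0,\qquad \partial_t(\rho u)+\big(\rho u^2+p(\rho)\big)_x+A\pi_x=-\rho V_x,\\
&0\le\rho\le A,\qquad \pi\ge0,\qquad (A-\rho)\pi=0.
\end{split}
\end{align}
The ends of $I$ are walls, where $\rho u=0$. We look for solutions that exist for all $t\ge0$, under these hypotheses:
\begin{itemize}
\item the pressure is $p(\rho)=\kappa\rho^\gamma$ with $\kappa>0$ and $\gamma>1$;
\item the initial data satisfy $0\le\rho^0\le A(0,\cdot)$, $M:=\int_I\rho^0\dd x>0$ and $\rho^0(u^0)^2\in L^1(I)$;
\item the \emph{roof} $A\in C^2([0,\infty)\times I)$ is bounded along with its first and second derivatives, and
\begin{align}
\label{eq:room}
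\Amin:=\inf A>0,\qquad \inf_{t\ge0}\int_IA(t,x)\dd x>M;
\end{align}
\item the potential $V\in C^2(I)$ satisfies $V_x(a)=V_x(b)=0$.
\end{itemize}
For $\gamma=2$, system \eqref{eq:system} is the congested shallow water model of Godlewski et al \cite{GPSW}, which describes flows in sewers or under ice. There $\rho$ is the water depth, $V$ is proportional to the height of the bottom, and $A$ is the gap between bottom and roof. (The force $A\pi_x$ is often written as $\rho\pi_x$; the two agree for regular solutions.) For $A\equiv1$ and $V\equiv0$, one obtains the \emph{free-congested Euler equations} \cite{BP,DHN}. To our knowledge, global existence for large data has been open even in that special case.

\subsection{Variational structure}
Let $X(t,\cdot):[0,M]\to I$ be the inverse distribution function of $\rho(t,\cdot)$, and put $Y(t,x)=\int_a^xA(t,y)\dd y$. Formally, \eqref{eq:system} is Newton's law in $L^2(0,M)$ for the potential energy
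\begin{align*}
\int_0^M\big[e(X_\xi)+V(X)\big]\dd\xi,\qquad e(z)=\frac{\kappa}{\gamma-1}z^{1-\gamma},
\end{align*}
subject to the constraint $\partial_\xi\big(Y(t,X)\big)\ge1$. In a \emph{congested} zone, where $\rho=A$, signals travel at infinite speed. When two such zones collide, their velocities change instantaneously and $\pi$ contains a Dirac mass in time. Since $\rho$ is discontinuous, the product $(A-\rho)\pi$ needs an interpretation.
\begin{dfn}
\label{dfn:weak}
A triple $(\rho,u,\pi)$ is a \emph{global weak solution} of \eqref{eq:system} if the following holds.
\begin{enumerate}
\item $\rho:[0,\infty)\to L^\infty(I)$ is weakly-$\star$ continuous with $\rho(0)=\rho^0$ and $0\le\rho\le A$, the function $\rho u^2$ lies in $L^\infty(0,T;L^1(I))$ for every $T$, and $\pi$ is a non-negative Radon measure on $[0,\infty)\times I$.
\item For all $\varphi\in C_c^\infty([0,\infty)\times I)$,
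\begin{align*}
\iint\rho(\varphi_t+u\varphi_x)\dd x\dd t+\int_I\rho^0\varphi(0,\cdot)\dd x=0,
\end{align*}
and if $\varphi$ vanishes at $x=a$ and $x=b$, then also
\begin{align*}
\iint\big[\rho u\varphi_t+(\rho u^2+p(\rho))\varphi_x-\rho V_x\varphi\big]\dd x\dd t+\int(A\varphi)_x\dd\pi+\int_I\rho^0u^0\varphi(0,\cdot)\dd x=0.
\end{align*}
\item For every compact set $\mathcal K\subset[0,\infty)\times(a,b)$,
\begin{align}
\label{eq:exclusion}
\lim_{r\downarrow0}\int_{\mathcal K}\bigg(\frac1{2r}\int_{x-r}^{x+r}(A-\rho)(t,y)\dd y\bigg)\dd\pi(t,x)=0.
\end{align}
\end{enumerate}
\end{dfn}
The average in \eqref{eq:exclusion} is continuous in $(t,x)$, so the condition is meaningful for the singular part $\pi^{\mathrm s}$ of $\pi$ as well. For the absolutely continuous part, it says that $(A-\rho)\pi^\ac=0$ a.e.

\subsection{Discretization}
Our construction rests on the idea of Matthes and Osberger \cite{MO} for drift diffusion equations: each time step is a minimization over piecewise affine inverse distribution functions, and the mesh is fine in comparison with the time step.

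Fix $\tau>0$ and an integer $K\ge2$, and let $\delta=M/K$. A state consists of nodes $a=x_0<x_1<\cdots<x_K=b$ and velocities $u_0,\ldots,u_K$ with $u_0=u_K=0$. The $k$th cell $(x_{k-1},x_k]$ carries the mass $\delta$. Its length, specific volume and density are
\begin{align*}
\ell_k=x_k-x_{k-1},\qquad z_k=\ell_k/\delta,\qquad\rho_k=1/z_k.
\end{align*}
We call $\xvec$ \emph{admissible at time $t$} if $\int_{x_{k-1}}^{x_k}A(t,x)\dd x\ge\delta$ for $k=1,\ldots,K$.
\medskip

\begin{center}
\fbox{\begin{minipage}{0.95\textwidth}
Start from a state $(\xvec^0,\uvec^0)$ with $\xvec^0$ admissible at time zero, and set $L=\tau^{-1/4}$. For $n\ge1$, let $\xvec^n$ be any minimizer of
\begin{align}
\label{eq:scheme}
\delta\sum_{k=1}^K\Big[\frac{(x_k-x_k^{n-1}-\tau u_k^{n-1})^2}{2\tau^2}+e(z_k)+V(x_k)\Big]
\end{align}
among all $\xvec$ that are admissible at time $n\tau$ and satisfy $\max_k|x_k-x_k^{n-1}|\le\tau L$. Then put $\uvec^n=(\xvec^n-\xvec^{n-1})/\tau$.
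\end{minipage}}
\end{center}
\medskip

The speed limit $L$ controls errors caused by the variation of the roof, and it leaves no trace in the limit. There is no artificial viscosity. Let $\pi_k^n\ge0$ be the multipliers for the admissibility constraints, see Proposition~\ref{prp:el}. The \emph{interpolants} of a discrete solution take the values $\rho_k^n$, $u_k^n$, $\pi_k^n$ on $((n-1)\tau,n\tau]\times(x^n_{k-1},x^n_k]$; initial states are interpolated in the same way.

\subsection{Existence and convergence results}
We prove two theorems.
\begin{thm}
\label{thm:main}
Under the hypotheses above, \eqref{eq:system} has a global weak solution. It is an entropy solution in the sense of Definition~\ref{dfn:entropy}, and in particular it satisfies the local energy inequality \eqref{eq:locnrj}.
\end{thm}
No smallness, bounded variation or positivity is required of the data, and nothing is assumed about the number or position of the congested zones.
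\begin{thm}
\label{thm:conv}
Consider a sequence of discrete solutions with time steps $\tau_j\to0$ and interpolants $(\rho_j,u_j,\pi_j)$. Assume that the initial states satisfy
\begin{align}
\label{eq:data}
\rho^0_j\to\rho^0\ \text{in $L^1(I)$},\qquad (\rho_j^0)^{1/2}u^0_j\to(\rho^0)^{1/2}u^0\ \text{in $L^2(I)$},
\end{align}
and that the \emph{inverse CFL condition}
\begin{align}
\label{eq:cfl}
\tau_j^{-1}\max\big\{\ell_k^n\,\big|\,1\le k\le K_j,\ 0\le n\tau_j\le T\big\}\to0
\end{align}
holds for every $T>0$. Then there are a subsequence and an entropy solution $(\rho,u,\pi)$ such that $\rho_j\to\rho$ and $\sqrt{\rho_j}u_j\to\sqrt\rho u$ strongly in $L^2((0,T)\times I)$ for every $T$, and $\pi_j\to\pi$ weakly-$\star$ as measures.
\end{thm}
A minimum principle guarantees \eqref{eq:cfl} if $\delta_j$ is exponentially small in $1/\tau_j$. That suffices for Theorem~\ref{thm:main}, but we do not know whether a polynomial relation would do. We make no claim about uniqueness.

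The obstacle in the proof is that $\pi_j$ is bounded only in $L^1$. The usual div-curl lemma does not apply, and the Tartar commutator relation acquires additional terms. One has to rule out a fine mixture of free and congested zones that sustains a macroscopic pressure. We do this by testing the modified relation with rapidly oscillating entropies, see Proposition~\ref{prp:reduction}.

\subsection{Related results from the literature}
Constrained Euler equations go back to Bouchut et al \cite{BBCR}. Global weak solutions are known in the \emph{pressureless} case $\kappa=0$ with a constant roof, by Berthelin \cite{Berthelin}; for Lagrangian constructions see Perrin and Westdickenberg \cite{PW} and Perrin \cite{Perrin}, and for a numerical scheme see Maury and Preux \cite{MP}. There the fluid moves freely between collisions, and no acoustic waves are present. With viscosity, weak solutions were obtained by Lions and Masmoudi \cite{LM}, and by Perrin and Zatorska \cite{PZ} for a variable threshold. Berthelin and Bouchut \cite{BB} treat a different inviscid model, in which excess mass is discarded.

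The closest results for $\kappa>0$ concern a constant roof. Bianchini and Perrin \cite{BP} obtain solutions, locally in time and for well-prepared $C^1$ data, as limits of flows with a singular pressure law. They point out that their compensated compactness argument does not extend to this limit. Ancona, Bianchini and Perrin \cite{ABP} handle small BV perturbations of a single congestion front. Variable roofs appear in Lannes' theory of floating structures \cite{Lannes}, for which Iguchi and Lannes \cite{IL} prove local well-posedness in a class of regular solutions.

Variational time steps like \eqref{eq:scheme} were introduced for the unconstrained Euler equations in \cite{GW,WW}, and convergence to measure-valued solutions is shown in \cite{CSW}. That an implicit Lagrangian step dissipates all convex entropies was exploited by Demoulini, Stuart and Tzavaras \cite{DST} in elastodynamics. Our substitute for the div-curl lemma \cite{Tartar} is an interaction functional of the kind used by Varadhan and by Golse and Perthame \cite{GP}. The use of exponential entropies with a large parameter goes back to Lax and DiPerna \cite{DiPerna}.

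\subsection{Outline of the paper}
Section~\ref{sct:prelims} collects facts about entropies. The Euler-Lagrange equations and the energy estimate are derived in Section~\ref{sct:discrete}. Section~\ref{sct:quality} contains the minimum principle, the discrete entropy balance and a gain of integrability. Both theorems are proved in Section~\ref{sct:convergence}.

\section{Preliminaries and notations}
\label{sct:prelims}
Let $\theta=(\gamma-1)/2$. After rescaling time, we may assume that $\kappa=\theta^2/\gamma$. We write
\begin{align*}
z=1/\rho,\qquad\sigma=\rho^\theta,\qquad e=\frac\theta{2\gamma}\sigma^2,\qquad\Amax=\sup A.
\end{align*}
Each of $\rho,z,\sigma,p,e$ determines the others, and derivatives with respect to them are taken at fixed $u$. Derivatives in $u$ are taken at fixed $\rho$. Note that $\sigma_z=-\theta\rho\sigma$, $p_\sigma=\theta\rho\sigma$, $e_z=-p$ and $e_p=z/\gamma$.

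\subsection{Weak entropies}
Let $\lambda=\frac1{2\theta}-\frac12>-\frac12$, and let $\mu$ be the probability measure on $[-1,1]$ with density proportional to $(1-s^2)^\lambda$. Following \cite{LPT}, associate to $\psi:\setR\to\setR$ the functions
\begin{align*}
S(\rho,u)=\int\psi(u+\sigma s)\dd\mu(s),\quad G(\rho,u)=\theta\rho\sigma\int s\,\psi(u+\sigma s)\dd\mu(s),\quad\eta=\rho S,\quad q=u\eta+G.
\end{align*}
Integration by parts shows that
\begin{align}
\label{eq:ibp}
(1+1/\theta)\int s\,h(s)\dd\mu=\int(1-s^2)h'(s)\dd\mu,\qquad\text{and in particular}\quad\int s^2\dd\mu=\theta/\gamma.
\end{align}
Hence $\psi=1$, $s$, $s^2/2$ give $(S,G)=(1,0)$, $(u,p)$, $(u^2/2+e,pu)$, respectively.
\begin{lem}
\label{lem:entropy}
For $\psi\in C^3(\setR)$, one has $S_z=-G_u$ and $G_p=S_u$. With supremum norms taken over $[u-\sigma,u+\sigma]$,
\begin{align}
\label{eq:Gbounds}
|G|\le p\|\psi'\|,\qquad|G_u|\le p\|\psi''\|,\qquad|G_{uu}|\le p\|\psi'''\|,\qquad|S_{ue}|\le\|\psi'''\|.
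\end{align}
If $\psi$ is convex, then $S$ is convex as a function of $(z,u)$.
\end{lem}
\begin{proof}
The first identity follows from $\sigma_z=-\theta\rho\sigma$. By \eqref{eq:ibp},
\begin{align*}
G_\sigma=\theta\rho\Big[(1+1/\theta)\int s\psi\dd\mu+\sigma\int s^2\psi'\dd\mu\Big]=\theta\rho\sigma S_u,
\end{align*}
which is the second. For \eqref{eq:Gbounds}, use $|\int s\,h(u+\sigma s)\dd\mu|\le(\theta/\gamma)\sigma\|h'\|$. Finally, with $c=\theta\rho\sigma$, the two identities give $S_{zz}=c^2S_{uu}$. So the Hessian of $S$ in direction $(\dot z,\dot u)$ equals
\begin{align*}
\int\psi''(u+\sigma s)\,\big(\dot u^2-2cs\,\dot z\dot u+c^2\dot z^2\big)\dd\mu,
\end{align*}
and the bracket is non-negative for $|s|\le1$.
\end{proof}
\begin{lem}
\label{lem:bregman}
The quantity $B(z',z)=e(z')-e(z)+p(z)(z'-z)$ satisfies
\begin{align*}
p(z)(z'-z)^2\le2\max(z,z')B(z',z),\qquad\big(\sigma(z')-\sigma(z)\big)^2\le(2\gamma/\theta)B(z',z).
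\end{align*}
\end{lem}
\begin{proof}
We have $B=\int_z^{z'}(p(z)-p(y))\dd y$, and $|p(z)-p(y)|\ge p(z)|y-z|/\max(z,z')$ for $y$ between $z$ and $z'$. This yields the first bound. The second holds because $e=\frac\theta{2\gamma}\sigma^2$ and $\sigma$ is a positive convex function of $z$.
\end{proof}

\subsection{Entropy solutions}
For a regular solution, $Au_x=-(A_t+uA_x)$ wherever $\pi>0$, and a short calculation gives
\begin{align*}
\partial_t\eta+(q+\pi\eta_u)_x=\pi\,\Sigma(t,x,u)-V_x\eta_u,\qquad\Sigma(t,x,v):=A_x\,\eta_{u\rho}(A,v)-(A_t+vA_x)\,S_{uu}(A,v).
\end{align*}
At an impact, $u$ jumps exactly where $\pi$ is concentrated. We therefore record the velocity $v$ at which the pressure acts.
\begin{dfn}
\label{dfn:entropy}
A global weak solution is an \emph{entropy solution} if there is a non-negative measure $\varpi$ on $[0,\infty)\times I\times\setR$ with $(t,x)$-marginal $\pi$ such that the following holds.
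\begin{enumerate}
\item On bounded time intervals, $\rho|u|^3$ is integrable and $|v|$ is $\varpi$-integrable.
\item The part of $\varpi$ lying over $\pi^\ac$ is concentrated on $\{v=u(t,x)\}$.
\item For every convex $\psi\in C^2(\setR)$ with bounded $\psi''$, and every non-negative $\varphi\in C^\infty_c([0,\infty)\times I)$,
\begin{align}
\label{eq:entropy}
\iint\big[\eta\varphi_t+q\varphi_x-V_x\eta_u\varphi\big]\dd x\dd t+\int\big[\eta_u(A,v)\varphi_x+\Sigma\varphi\big]\dd\varpi+\int_I\eta(\rho^0,u^0)\varphi(0,\cdot)\dd x\ge0,
\end{align}
provided that $\psi$ is even or that $\varphi$ vanishes at $x=a$ and $x=b$.
\end{enumerate}
\end{dfn}
The choices $\psi=\pm1$ and $\psi=\pm s$ reproduce part (2) of Definition~\ref{dfn:weak}. The choice $\psi=s^2/2$ gives
\begin{align}
\label{eq:locnrj}
\partial_t\big(\tfrac12\rho u^2+\rho e\big)+\partial_x\Big(\big(\tfrac12\rho u^2+\rho e+p\big)u+A\int v\,\varpi(\mathrm dv)\Big)\le-\rho uV_x-A_t\pi,
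\end{align}
with no flux through the walls.

\subsection{Two classical results}
The first is the reduction theorem for the unconstrained equations. It is due to DiPerna \cite{DiPerna}, Ding, Chen and Luo \cite{DCL}, Lions, Perthame and Tadmor \cite{LPT}, and Lions, Perthame and Souganidis \cite{LPS}, for successive ranges of $\gamma$; see also \cite[Sections 6--7]{CP}.
\begin{thm}
\label{thm:classical}
Let $\gamma>1$, and let $\nu$ be a compactly supported probability measure on $\{(\rho,u)\,|\,\rho\ge0\}$ such that
\begin{align*}
\avg\nu{q_1\eta_2-q_2\eta_1}=\avg\nu{q_1}\avg\nu{\eta_2}-\avg\nu{q_2}\avg\nu{\eta_1}
\end{align*}
for the pairs generated by any $\psi_1,\psi_2\in C^\infty_c(\setR)$. Then $\nu$ is a Dirac mass, or it is supported in $\{\rho=0\}$.
\end{thm}
The second concerns the real entire function $J(y)=\int\mathrm e^{iys}\dd\mu(s)$. By Poisson's integral, $J$ is a positive multiple of $y^{-\lambda-1/2}J_{\lambda+1/2}(y)$, and the asymptotics of Bessel functions \cite{Watson} imply
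\begin{align}
\label{eq:bessel}
|J(y)|+|J'(y)|\le C(1+y)^{-\lambda-1}\quad\text{for $y\ge0$},\qquad\limsup_{y\to\infty}y^{\lambda+1}|J(y)|>0.
\end{align}

\section{Time-discrete evolution}
\label{sct:discrete}
From now on, $\tau$ is sufficiently small and $\delta\le1$. We fix $T>0$, and $N$ is the least integer with $N\tau\ge T$. Constants $C$ and $\bigo$-terms may depend on the data, on $T$, on a bound for the initial energy, and on $\psi$ and $\varphi$ where these occur. They do not depend on $\tau$ or $\delta$.

Quantities without a time index belong to step $n$. We write $\Delta u_k=u_k^n-u_k^{n-1}$ and likewise for other quantities, and
\begin{align*}
A_k=A(n\tau,x_k),\quad w_k=u_k-u_{k-1},\quad[p]_k=p_{k+1}-p_k,\quad g_k=\int_{x_{k-1}}^{x_k}A(n\tau,x)\dd x-\delta\ge0,
\end{align*}
with $[\pi]_k$ and $[e]_k$ defined like $[p]_k$. Cell $k$ is \emph{congested} if $g_k=0$. The symbol $\sum_{n,k}$ means summation over $1\le n\le N$ and $1\le k\le K$. Observe that $\rho_k\le\Amax$ and
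\begin{align}
\label{eq:kinematic}
\Delta\ell_k=\delta\,\Delta z_k=\tau w_k.
\end{align}

\subsection{Euler-Lagrange equations}
\begin{prp}
\label{prp:el}
The scheme is well-defined. In every step there are numbers $\pi_k$ and $f_k$ such that
\begin{align}
\label{eq:el}
\delta\,\Delta u_k=-\tau\big([p]_k+A_k[\pi]_k\big)-\tau\delta\big(V_x(x_k)+f_k\big),\qquad\pi_k\ge0,\quad\pi_kg_k=0,\quad f_ku_k=L|f_k|.
\end{align}
Here $k=1,\ldots,K$, with the conventions $\rho_{K+1}=\rho_K$, $\pi_{K+1}=\pi_K$ and $f_K=0$.
\end{prp}
\begin{proof}
Let $c(t)=Y(t,b)-M$, which is bounded away from zero by \eqref{eq:room}. The numbers $y_k=Y((n-1)\tau,x_k^{n-1})-k\delta$ are non-decreasing in $k$ and run from $0$ to $c((n-1)\tau)$. Define $x_k$ by
\begin{align*}
Y(n\tau,x_k)=k\delta+y_k\,c(n\tau)/c((n-1)\tau).
\end{align*}
Then $\xvec$ is admissible at time $n\tau$, and $|x_k-x_k^{n-1}|\le C\tau\le\tau L$. So there is a competitor in \eqref{eq:scheme}.

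In the coordinates $Y(n\tau,x_k)$, the competitors form a compact polyhedron, on which the functional is $C^1$. Thus a minimizer exists, and since the constraints are affine, it satisfies the Karush-Kuhn-Tucker conditions. These are \eqref{eq:el} for $k<K$. For $k=K$, both sides of the equation vanish.
\end{proof}

\subsection{Congested cells}
Although \eqref{eq:el} only involves a combination of $[p]_k$ and $[\pi]_k$, it controls each of them.
\begin{lem}
\label{lem:jumps}
For $x\in[x_{k-1},x_k]$, one has $\rho_k\le A(n\tau,x)+C\delta$. If cell $k$ is congested, then $\ell_k\le\delta/\Amin$ and $|\rho_k-A(n\tau,x)|\le C\delta$. Moreover,
\begin{align}
\label{eq:jumps}
|[p]_k|+|[\pi]_k|\le C\frac\delta\tau\big(|\Delta u_k|+\tau+\tau|f_k|\big).
\end{align}
\end{lem}
\begin{proof}
The density $\rho_k$ is at most the average of $A$ over the cell, with equality if the cell is congested. If $\rho_k\ge\Amin$, then $\ell_k\le\delta/\Amin$. This proves the first two claims.

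If $[\pi]_k>0$, then cell $k+1$ is congested, so $\rho_{k+1}\ge A_k-C\delta\ge\rho_k-2C\delta$, and $[p]_k\ge-C\delta$. Likewise, $[\pi]_k<0$ implies $[p]_k\le C\delta$. Hence $|[p]_k|+A_k|[\pi]_k|\le|[p]_k+A_k[\pi]_k|+C\delta$, and \eqref{eq:jumps} follows from \eqref{eq:el}.
\end{proof}
The next lemma is the discrete form of $(Au)_x\le-A_t$ in a congested zone.
\begin{lem}
\label{lem:congested}
If cell $k$ is congested in step $n\ge1$, then there is a $\Gamma_k\ge0$ with
\begin{align}
\label{eq:congested}
\tau(A_ku_k-A_{k-1}u_{k-1})=-\Gamma_k-\tau\int_{x_{k-1}}^{x_k}A_t(n\tau,x)\dd x+\bigo(\tau^{3/2}\delta).
\end{align}
\end{lem}
\begin{proof}
Let $\tilde u$ be the affine function with values $u_{k-1},u_k$ at $x_{k-1},x_k$. All integrals below are over the cell. Since $|\tilde u|\le L$ and $\tau^2L^2=\tau^{3/2}$,
\begin{align*}
m:=\int A\big((n-1)\tau,x-\tau\tilde u(x)\big)\dd x=\delta-\tau\int(A_t+\tilde uA_x)\dd x+\bigo(\tau^{3/2}\delta).
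\end{align*}
In particular, $m=\delta(1+\bigo(\tau L))$. The map $x\mapsto x-\tau\tilde u(x)$ takes the cell onto its predecessor, so $g_k^{n-1}+\delta=m(1-\tau w_k/\ell_k)$. With $\Gamma_k:=\delta g_k^{n-1}/m$, this becomes
\begin{align*}
\tau\int A\tilde u_x\dd x=\frac{\tau w_k\delta}{\ell_k}=-\Gamma_k+\frac\delta m(m-\delta)=-\Gamma_k-\tau\int(A_t+\tilde uA_x)\dd x+\bigo(\tau^{3/2}\delta).
\end{align*}
Now add $\tau\int\tilde uA_x\dd x$ to both sides.
\end{proof}
For the other cells we set $\Gamma_k=0$.

\subsection{Energy dissipation}
Define the energy and the local dissipation by
\begin{align*}
\nrj^n=\delta\sum_{k=1}^K\big(\tfrac12u_k^2+e(z_k)\big),\qquad d_k^n=\delta\big(\tfrac12|\Delta u_k|^2+B(z_k^{n-1},z_k^n)+\tau L|f_k|\big)+\pi_k\Gamma_k.
\end{align*}
\begin{prp}
\label{prp:energy}
One has
\begin{align}
\label{eq:energy}
\max_{n\le N}\nrj^n+\sum_{n,k}d_k^n+\tau\delta\sum_{n,k}\pi_k^n\le C.
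\end{align}
In particular, $\tau\delta\sum_{n,k}|f_k^n|\le C\tau^{1/4}$.
\end{prp}
\begin{proof}
Let $\mathcal D^n$ and $\Pi^n$ be the sums of $d_k^m$ and of $\tau\delta\pi_k^m$ over all $k$ and $1\le m\le n$. Multiply \eqref{eq:el} by $u_k$ and sum by parts. By \eqref{eq:kinematic}, $\tau p_kw_k=-\delta(\Delta e_k+B(z_k^{n-1},z_k^n))$, and by \eqref{eq:congested}, $\tau\pi_k(A_ku_k-A_{k-1}u_{k-1})\le-\pi_k\Gamma_k+C\tau\delta\pi_k$. Therefore
\begin{align}
\label{eq:e1}
\nrj^n+\mathcal D^n\le C+C\tau\sum_{m\le n}\nrj^m+C\Pi^n.
\end{align}
To bound $\Pi^n$, multiply \eqref{eq:el} by
\begin{align*}
\beta_k=\frac1{A_k}\Big(\frac kKY(n\tau,b)-Y(n\tau,x_k)\Big).
\end{align*}
These numbers are bounded, $\beta_0=\beta_K=0$, and
\begin{align*}
|\beta_k-\beta_{k-1}|\le C(\delta+\ell_k),\qquad|\Delta\beta_k|\le C\tau(1+|u_k|).
\end{align*}
On a congested cell, $A_k\beta_k-A_{k-1}\beta_{k-1}=\delta(Y(n\tau,b)/M-1)\ge\delta/C$ by \eqref{eq:room}. Sum by parts in $k$ on the right-hand side and in time on the left-hand side. Since $p_k\le p(\Amax)$, we find
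\begin{align}
\label{eq:e2}
\Pi^n\le C+C\sqrt{\nrj^n}+C\tau\sum_{m\le n}\nrj^m+C\mathcal D^n/L.
\end{align}
Insert \eqref{eq:e2} in \eqref{eq:e1}, absorb the terms with $\sqrt{\nrj^n}$ and $\mathcal D^n/L$, and apply the discrete Gronwall lemma.
\end{proof}

\section{Qualitative properties of the discretization}
\label{sct:quality}

\subsection{The minimum principle}
The following lower bound on the density is crude, but it shows that \eqref{eq:cfl} can be met.
\begin{prp}
\label{prp:min}
If $\tau w_k^0\le\ell_k^0$ for all $k$, then $\max_k\ell_k^n\le3^n\max\big(\delta/\Amin,\max_k\ell_k^0\big)$ for all $n$.
\end{prp}
\begin{proof}
Let cell $k$ be the longest in step $n$, and suppose that $\ell_k>\delta/\Amin$. Then $\pi_k=0$, and $p_k$ is minimal. Denote by $\mathsf P$ the projection of $\setR$ onto $[-L,L]$. Equation \eqref{eq:el} says that
\begin{align*}
u_l=\mathsf P\Big(u_l^{n-1}-\frac\tau\delta\big([p]_l+A_l[\pi]_l\big)-\tau V_x(x_l)\Big).
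\end{align*}
Since $\mathsf P$ is monotone,
\begin{align*}
u_k\le\mathsf P\big(u_k^{n-1}-\tau V_x(x_k)\big),\qquad u_{k-1}\ge\mathsf P\big(u_{k-1}^{n-1}-\tau V_x(x_{k-1})\big).
\end{align*}
These inequalities also hold at the walls, where $V_x=0$. Thus $w_k\le(w_k^{n-1})_++\tau\ell_k\max|V_{xx}|$. Further, $\tau w_k^{n-1}\le\ell_k^{n-1}$, by hypothesis for $n=1$ and by \eqref{eq:kinematic} otherwise. So $(1-\tau^2\max|V_{xx}|)\ell_k\le2\ell_k^{n-1}$, and $\ell_k\le3\ell_k^{n-1}$. The claim follows by induction.
\end{proof}

\subsection{Entropy balance}
Put $\eps=\tau^{-1}\max_{n\le N}\max_k\ell_k^n$, and assume that $\eps\le1$. Then, by \eqref{eq:kinematic},
\begin{align}
\label{eq:eps}
|w_k^n|\le\eps\quad(n\ge1),\qquad z_k^n\le\eps\tau/\delta,\qquad\delta\le\Amax\eps\tau.
\end{align}
Let $\Psi$ be the set of all $\psi\in C^3(\setR)$ for which $\psi'''$ has compact support. For such $\psi$, the function $\Sigma$ is independent of $v$ near $v=\pm\infty$, and so it is bounded. Define $S_k=S(\rho_k,u_k)$ and the numerical flux
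\begin{align*}
F_k=G(\rho_{k+1},u_k)+\pi_{k+1}h_k,\qquad h_k=\eta_u(A_k,u_k),\qquad k=0,\ldots,K.
\end{align*}
\begin{prp}
\label{prp:balance}
For $\psi\in\Psi$,
\begin{align}
\label{eq:balance}
\delta\,\Delta S_k+\tau(F_k-F_{k-1})=R_k:=\tau\ell_k\pi_k\Sigma(n\tau,x_k,u_k)-\tau\delta V_x(x_k)S_u(\rho_k,u_k)-D_k+\err_k.
\end{align}
Here $|D_k|\le Cd_k$, with $D_k\ge0$ if $\psi$ is convex, and $\sum_{n,k}|\err_k^n|\le C(\eps+\tau^{1/4})$. In particular, $\sum_{n,k}|R_k^n|\le C$.
\end{prp}
\begin{proof}
Derivatives of $S$ and $G$ without arguments are evaluated at $(\rho_k,u_k)$. Write
\begin{align*}
\Delta S_k=S_z\Delta z_k+S_u\Delta u_k-b_k.
\end{align*}
Apply the convexity statement of Lemma~\ref{lem:entropy} to $\|\psi''\|_\infty s^2/2\pm\psi$. It shows that $\delta|b_k|\le Cd_k$. It also shows that $b_k\ge0$ for convex $\psi$. Using $S_z=-G_u$, \eqref{eq:kinematic} and \eqref{eq:el}, we obtain
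\begin{align}
\label{eq:raw}
\delta\,\Delta S_k+\tau(F_k-F_{k-1})=\tau(r_1+r_2+r_3)+\tau\pi_k(h_k-h_{k-1})-\tau\delta S_u\big(V_x(x_k)+f_k\big)-\delta b_k,
\end{align}
where
\begin{align*}
r_1&=G(\rho_k,u_k)-G(\rho_k,u_{k-1})-G_uw_k,\\
r_2&=G(\rho_{k+1},u_k)-G(\rho_k,u_k)-S_u[p]_k,\\
r_3&=A_k\big(S_u(A_k,u_k)-S_u\big)[\pi]_k.
\end{align*}

The terms $r_i$ are the errors of the spatial discretization. By \eqref{eq:Gbounds}, Lemma~\ref{lem:bregman} and \eqref{eq:eps},
\begin{align*}
\tau|r_1|\le C\frac{\delta^2}\tau p_k|\Delta z_k|^2\le C\eps d_k.
\end{align*}
Since $G_p=S_u$ and $S_{ue}$ is bounded, $|r_2|\le C|[e]_k||[p]_k|$. If $[\pi]_k\neq0$, then cell $k$ or cell $k+1$ is congested, and Lemma~\ref{lem:jumps} gives $|r_3|\le C(|[e]_k|+\delta)|[\pi]_k|$. Let $y=|[p]_k|+|[\pi]_k|+\delta$. Because $e$ is bounded and $e_p=z/\gamma$,
\begin{align*}
|r_2|+|r_3|\le C\min\big(y,(\eps\tau/\delta)y^2\big).
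\end{align*}
By \eqref{eq:jumps}, $y\le y'+y''$ with $y'=C(\delta/\tau)(|\Delta u_k|+\tau)$ and $y''=C\delta|f_k|$. Use the quadratic bound if $y'\ge y''$ and the linear one otherwise. The result is
\begin{align*}
\tau(|r_2|+|r_3|)\le C\eps(d_k+\delta\tau^2)+C\tau\delta|f_k|.
\end{align*}

Next, let cell $k$ be congested. By the mean value theorem,
\begin{align*}
h_k-h_{k-1}=\eta_u(A_k,u_k)-\eta_u(A_{k-1},u_k)+c_k\big[(A_ku_k-A_{k-1}u_{k-1})-u_k(A_k-A_{k-1})\big],
\end{align*}
where $c_k=S_{uu}(A_{k-1},\tilde v)$ for some $\tilde v$ between $u_{k-1}$ and $u_k$. The difference $c_k-S_{uu}(A_k,u_k)$ is $\bigo(\eps)$, and it vanishes if $|u_k|$ exceeds a constant. The errors from linearizing in $x$ are $\bigo(\delta^2L)$, and $\delta L\le C\sqrt\tau$. With \eqref{eq:congested}, we conclude that
\begin{align*}
\tau(h_k-h_{k-1})=\tau\ell_k\Sigma(n\tau,x_k,u_k)-c_k\Gamma_k+\tau\delta\,\bigo(\eps+\sqrt\tau).
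\end{align*}
Finally, if $f_k\ne0$, then $u_k=\pm L$, and $f_kS_u=c_k'L|f_k|+\bigo(|f_k|)$ with $c_k'=\psi''(\pm\infty)$.

Set $D_k=\delta b_k+c_k\pi_k\Gamma_k+c_k'\tau\delta L|f_k|$. This has the stated properties, and the remaining terms are summed by means of Proposition~\ref{prp:energy}.
\end{proof}
We also need to compare $F_k$ with the flux $\cG_k=G(\rho_k,u_k)+\pi_k\eta_u(\rho_k,u_k)$ of the interpolants.
\begin{lem}
\label{lem:flux}
If $\psi\in\Psi$ has bounded derivative, then $|F_{k-1}|+|\cG_k|\le C(1+\pi_k)$, and
\begin{gather}
\label{eq:flux}
|F_{k-1}-\cG_k|\le C\eps(1+\pi_k),\qquad\tau\delta\sum_{n,k}|F_k-\cG_k|\le C\eps,\\
\label{eq:DeltaS}
\delta\sum_{n,k}|\Delta S_k|^2\le C,\qquad\delta\sum_{n,k}|\Delta S_k|\le C\tau^{-1/2}.
\end{gather}
\end{lem}
\begin{proof}
The pointwise bounds follow from \eqref{eq:Gbounds}, \eqref{eq:eps} and Lemma~\ref{lem:jumps}. Further, $|F_k-\cG_k|\le C(|[p]_k|+|[\pi]_k|+\delta\pi_k)$. By \eqref{eq:jumps} and \eqref{eq:energy}, the sum in \eqref{eq:flux} is thus at most $C\delta\tau^{-1/2}\le C\eps$. For \eqref{eq:DeltaS}, combine $|\Delta S_k|\le C(|\Delta u_k|+|\Delta\sigma_k|)$ with Lemma~\ref{lem:bregman}, \eqref{eq:energy} and the Cauchy-Schwarz inequality.
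\end{proof}

\subsection{Higher integrability}
The following estimate adapts an argument from \cite{LPT}.
\begin{prp}
\label{prp:cubic}
One has $\tau\delta\sum_{n,k}\big(|u_k|^3+\pi_k|u_k|\big)\le C$.
\end{prp}
\begin{proof}
Let $\bar\sigma=\Amax^\theta$. Choose a convex $\psi\in\Psi$ with $\psi=0$ on $(-\infty,\bar\sigma]$ and $\psi''=1$ on $[\bar\sigma+1,\infty)$. Then $F_0=F_K=0$, and $F_k\ge0$, $S_ku_k\ge0$ for all $k$. Multiply \eqref{eq:balance} by $x_k^{n-1}$ and sum by parts:
\begin{align*}
\tau\sum_{n,k}\big(\ell_k^{n-1}F^n_{k-1}+\delta S^n_ku^n_k\big)=\delta\sum_k\big(x_k^NS_k^N-x_k^0S_k^0\big)-\sum_{n,k}x_k^{n-1}R_k^n\le C.
\end{align*}
Now $\ell_k^{n-1}\ge\delta/\Amax$, and with $c=2\bar\sigma+2$, we have $F_{k-1}\ge\Amin\pi_k(u_k-c)_+$ and $S_k\ge\frac12(u_k-c)_+^2$. In view of \eqref{eq:energy}, this controls the positive part of $u_k$. For the negative part, use $\psi(-s)$ instead.
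\end{proof}

\section{Convergence}
\label{sct:convergence}
We now work under the hypotheses of Theorem~\ref{thm:conv}, so that $\tau\to0$ and $\eps\to0$ as $j\to\infty$. Subsequences are not relabeled. By a diagonal argument, they can be chosen independently of $T$. For a given $\psi$, we write
\begin{align*}
\eta_j=\eta(\rho_j,u_j),\qquad\cG_j=G(\rho_j,u_j)+\pi_j\eta_u(\rho_j,u_j),\qquad Q_j=u_j\eta_j+\cG_j.
\end{align*}
Let $\zeta\in C_c^\infty(-1,1)$ be even and non-negative, with $\zeta(0)>0$ and unit integral. Put $\zeta_r(x)=\zeta(x/r)/r$. All convolutions are in $x$.

\subsection{Weak compactness}
By \eqref{eq:energy}, $|\int_I\phi\,(\rho_j(t)-\rho_j(t'))\dd x|\le C\|\phi'\|_\infty(|t-t'|+\tau)$ for every $\phi\in C^1(I)$. The Arzel\`a-Ascoli theorem provides a weakly-$\star$ continuous limit $\rho$, with $\rho(0)=\rho^0$ and $0\le\rho\le A$. Moreover, $\zeta_r*\rho_j\to\zeta_r*\rho$ locally uniformly.

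By Proposition~\ref{prp:cubic}, $\rho_j^{1/3}u_j$ is bounded in $L^3((0,T)\times I)$. Take the Young measure of $(\rho_j,\rho_j^{1/3}u_j)$ and express it in the variables $(\rho,u)$, identifying all vacuum states with $(0,0)$. This gives probability measures $\nu_{t,x}$ on $[0,A(t,x)]\times\setR$, with $\avg\nu{\rho|u|^3}$ integrable, such that
\begin{align}
\label{eq:young}
H(\rho_j,u_j)\rightharpoonup\avg{\nu}H\quad\text{weakly in $L^1$}
\end{align}
whenever $H$ is continuous for $\rho>0$ and $|H|\le C\rho(1+u^2)$. Indeed, such an $H$ is a continuous function of $(\rho,\rho^{1/3}u)$ with at most quadratic growth.

The images of $\pi_j\dd x\dd t$ under $(t,x)\mapsto(t,x,u_j(t,x))$ are bounded by \eqref{eq:energy} and tight by Proposition~\ref{prp:cubic}. They converge to a measure $\varpi$ for which $|v|$ is integrable on bounded time intervals, and we let $\pi$ be its $(t,x)$-marginal. Lemma~\ref{lem:jumps} shows that $\rho_j=A+\bigo(\tau)$ on $\{\pi_j>0\}$. Thus, for bounded $H$ that are Lipschitz on $[\Amin,\Amax]\times\setR$,
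\begin{align}
\label{eq:varpi}
\iint\varphi\,\pi_jH(\rho_j,u_j)\dd x\dd t\to\int\varphi\,H(A,v)\dd\varpi.
\end{align}
Disintegrate the part of $\varpi$ over $\pi^\ac$ with respect to Lebesgue measure. This yields finite measures $\varpi_{t,x}$ of mass $\pi^\ac(t,x)$, which we regard as measures on the line $\{A(t,x)\}\times\setR$. The limit in \eqref{eq:varpi} then has the absolutely continuous part $\avg{\varpi_{t,x}}H$.

\subsection{An interaction estimate}
The next proposition replaces the div-curl lemma. It requires only an $L^1$ bound on the fluxes.
\begin{prp}
\label{prp:interaction}
Let $\psi_1,\psi_2\in\Psi$ be bounded, and let $\varphi\in C_c^\infty([0,T)\times(a,b))$. Then, for all small $r>0$, and with $C$ independent of $r$,
\begin{align}
\label{eq:interaction}
\limsup_{j\to\infty}\bigg|\iint\varphi\Big[Q^1_j\big(\eta_j^2-\zeta_r*\eta_j^2\big)-Q_j^2\big(\eta_j^1-\zeta_r*\eta_j^1\big)\Big]\dd x\dd t\bigg|\le Cr.
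\end{align}
Superscripts $1$ and $2$ refer to $\psi_1$ and $\psi_2$.
\end{prp}
\begin{proof}
Put $\varphi_k=\varphi(n\tau,x_k)$ and
\begin{align*}
\chi_{kl}=\mathbf 1_{\{l\le k\}}-\int_{-\infty}^{x_k-x_l}\zeta_r(y)\dd y,\qquad\mathcal I^n=\delta^2\sum_{k,l=1}^K\varphi_k\chi_{kl}S^1_kS^2_l.
\end{align*}
The nodes are ordered, so $\chi_{kl}=0$ unless $|x_k-x_l|<r$. They are also at least $\delta/\Amax$ apart. Hence, for large $j$,
\begin{align}
\label{eq:schur}
\delta\sum_l|\chi_{kl}|\le Cr,\qquad\delta\sum_k|\chi_{kl}|\le Cr,\qquad|\mathcal I^n|\le Cr.
\end{align}
We write $\simeq$ if two expressions differ by at most $Cr+o(1)$ as $j\to\infty$ with $r$ fixed. The increment $\Delta\mathcal I^n$ is $\delta^2$ times the sum over $k$ and $l$ of
\begin{align*}
\varphi_k\chi_{kl}\big(\Delta S^1_k\,S_l^2+S_k^1\,\Delta S_l^2-\Delta S^1_k\,\Delta S_l^2\big)+\big(\varphi_k\Delta\chi_{kl}+\chi_{kl}^{n-1}\Delta\varphi_k\big)S_k^{1,n-1}S_l^{2,n-1}.
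\end{align*}
After summation over $n$, the term with $\Delta S^1_k\Delta S^2_l$ is $\simeq0$ by \eqref{eq:schur} and \eqref{eq:DeltaS}. So is the term with $\Delta\varphi_k$, because $|\Delta\varphi_k|\le C\tau(1+|u_k|)$. Three terms remain. In each of them, nodal values of smooth functions may be exchanged for cell averages, since $\ell_k\le\eps\tau$.

For the first, let $W_k=\delta\sum_l\chi_{kl}S_l^2=\bigo(r)$, and observe that
\begin{align*}
W_k-W_{k-1}=\int_{x_{k-1}}^{x_k}\Big(\eta_j^2-\delta\sum_l\zeta_r(x-x_l)S_l^2\Big)\dd x.
\end{align*}
Insert \eqref{eq:balance} and sum by parts. The contributions of $R^1_k$ and of $\varphi_k-\varphi_{k-1}$ carry the factor $W=\bigo(r)$. By \eqref{eq:flux},
\begin{align*}
\delta\sum_{n,k}\varphi_kW_k\Delta S_k^1\simeq\tau\sum_{n,k}\varphi_kF^1_{k-1}(W_k-W_{k-1})\simeq\iint\varphi\,\cG_j^1\big(\eta_j^2-\zeta_r*\eta_j^2\big).
\end{align*}
For the second, note that $\chi_{k0}=\chi_{kK}=0$ if $\varphi_k\ne0$ and $r$ is small. So \eqref{eq:balance} gives
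\begin{align*}
\delta\sum_l\chi_{kl}\Delta S^2_l=\sum_l\chi_{kl}R_l^2-\tau F_k^2+\tau\sum_lF^2_{l-1}\int_{x_{l-1}}^{x_l}\zeta_r(x_k-y)\dd y.
\end{align*}
Using \eqref{eq:schur} and both estimates in \eqref{eq:flux}, we get
\begin{align*}
\delta^2\sum_{n,k,l}\varphi_k\chi_{kl}S_k^1\Delta S_l^2\simeq\iint\varphi\,\eta_j^1\big(\zeta_r*\cG_j^2-\cG_j^2\big).
\end{align*}
For the third, $\Delta\chi_{kl}=-\tau\zeta_r(x_k-x_l)(u_k-u_l)+\bigo(r^{-2}\tau^{3/2})$. Replacing $S^{n-1}$ by $S^n$ costs $\bigo(r^{-1}\tau^{1/4})$ in total, by \eqref{eq:DeltaS}. This term is therefore
\begin{align*}
\simeq\iint\varphi\big[\eta_j^1\,\zeta_r*(u_j\eta_j^2)-u_j\eta_j^1\,\zeta_r*\eta_j^2\big].
\end{align*}
The three terms add up to $\mathcal I^N-\mathcal I^0\simeq0$, that is,
\begin{align*}
\iint\varphi\big[Q_j^1\eta_j^2-Q_j^2\eta_j^1-Q_j^1\,\zeta_r*\eta_j^2+\eta_j^1\,\zeta_r*Q_j^2\big]\simeq0.
\end{align*}
In the last product, move the convolution to the other factor. Since $|\zeta_r*(\varphi\eta_j^1)-\varphi\,\zeta_r*\eta_j^1|\le Cr$ and $Q_j^2$ is bounded in $L^1$, we arrive at \eqref{eq:interaction}.
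\end{proof}
For a pair of measures $(\nu,\varpi)$, we abbreviate $\bar\eta=\avg\nu\eta$ and $\bar Q=\avg\nu q+\avg\varpi{\eta_u}$.
\begin{prp}
\label{prp:commutator}
For a.e.\ $(t,x)$, the measures $\nu=\nu_{t,x}$ and $\varpi=\varpi_{t,x}$ satisfy
\begin{align}
\label{eq:commutator}
\avg\nu{q_1\eta_2-q_2\eta_1}+\avg\varpi{\eta_{1,u}\eta_2-\eta_{2,u}\eta_1}=\bar Q_1\bar\eta_2-\bar Q_2\bar\eta_1
\end{align}
for all complex-valued $\psi_1,\psi_2\in C^1(\setR)$ that are bounded and have bounded derivatives.
\end{prp}
\begin{proof}
First let $\psi_1,\psi_2\in C_c^\infty(\setR)$ be real. By \eqref{eq:young} and \eqref{eq:varpi}, $Q_j^1\eta_j^2-Q_j^2\eta_j^1$ converges to a measure $\mathfrak m$ whose absolutely continuous part is the left-hand side of \eqref{eq:commutator}. Similarly, the limit of $Q_j^i$ has the absolutely continuous part $\bar Q_i$.

Fix $r$, and consider points at distance more than $r$ from the walls. We identify the limit of $Q_j^1\,\zeta_r*\eta_j^2$. The functions $\zeta_r*\eta_j^2$ are uniformly Lipschitz in $x$, and they differ by $o(1)$ from $\delta\sum_k\zeta_r(x-x_k)S_k^2$. By \eqref{eq:balance}, the latter expression changes in step $n$ by at most $C_r\Lambda^n$, where
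\begin{align*}
\Lambda^n=\sum_k|R_k^2|+\tau\Big(1+\delta\sum_k\pi_k\Big),\qquad\sum_{n\le N}\Lambda^n\le C.
\end{align*}
Along a subsequence, the measures on the time axis with masses $\Lambda^n$ at $n\tau$ converge to a measure $\Lambda$, and $Q_j^1\,\zeta_r*\eta_j^2$ converges to a measure $\mathfrak m_r$.

Let $(t,x)$ be a Lebesgue point of $\zeta_r*\bar\eta_2$, which is the weak limit of $\zeta_r*\eta_j^2$, and assume that $t$ is not one of the countably many atoms of $\Lambda$. If $U_s$ is the square with center $(t,x)$ and side $s$, then
\begin{align*}
\lim_{s\downarrow0}\limsup_{j\to\infty}\sup_{U_s}\big|\zeta_r*\eta_j^2-(\zeta_r*\bar\eta_2)(t,x)\big|=0.
\end{align*}
We have $|Q_j^1|\le C(1+\rho_j|u_j|+\pi_j)$, and the right-hand side converges to a measure with singular part $C\pi^{\mathrm s}$. Lebesgue's differentiation theorem now shows that $\mathfrak m_r^\ac=\bar Q_1\,\zeta_r*\bar\eta_2$. Also, $|\mathfrak m_r^{\mathrm s}|\le C\pi^{\mathrm s}$ with $C$ independent of $r$. The same holds with the indices exchanged.

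Insert this in \eqref{eq:interaction} and let $r\downarrow0$:
\begin{align*}
\bigg|\int\varphi\dd\mathfrak m-\iint\varphi\big(\bar Q_1\bar\eta_2-\bar Q_2\bar\eta_1\big)\dd x\dd t\bigg|\le C\int|\varphi|\dd\pi^{\mathrm s},
\end{align*}
where now $C$ does not depend on $\varphi$. Comparing absolutely continuous parts, we obtain \eqref{eq:commutator} a.e.

There is a countable subset of $C_c^\infty(\setR)$ such that every real $\psi$ as in the statement is the limit in $C^1_{\mathrm{loc}}$ of a $C^1$-bounded sequence from that subset. Dominated convergence and bilinearity finish the proof.
\end{proof}

\subsection{Strong compactness}
We come to the central step.
\begin{prp}
\label{prp:reduction}
Let $A>0$ be a number. Let $\nu$ be a probability measure on $[0,A]\times\setR$ with $\avg\nu{\rho u^2}<\infty$, and let $\varpi$ be a finite non-negative measure on $\{A\}\times\setR$. Assume that \eqref{eq:commutator} holds for all $\psi_1,\psi_2$ as in Proposition~\ref{prp:commutator}. Then $\nu$ is a Dirac mass or is supported in $\{\rho=0\}$, and $\varpi$ is a multiple of $\nu$.
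\end{prp}
\begin{proof}
Write $\bar\rho=\avg\nu\rho$ and $\bar m=\avg\nu{\rho u}$. For $\omega>0$, the function $\psi(s)=\mathrm e^{i\omega s}$ generates
\begin{align*}
\eta=\rho J(\omega\sigma)\mathrm e^{i\omega u},\qquad G=-i\theta\rho\sigma J'(\omega\sigma)\mathrm e^{i\omega u},\qquad\eta_u=i\omega\eta.
\end{align*}
Apply \eqref{eq:commutator} to $\psi$ and $1$, and then to $\psi$ and its complex conjugate $\psi^*$. This gives
\begin{align}
\label{eq:rel1}
(A-\bar\rho)\avg\varpi{\eta_u}&=\bar\rho\avg\nu q-\bar m\bar\eta-\avg\nu{\rho G},\\
\label{eq:rel2}
\omega A^2J(\omega A^\theta)^2\,|\varpi|&=\operatorname{Im}\big(\bar Q\bar\eta^*-\avg\nu{G\eta^*}\big),
\end{align}
where $|\varpi|$ is the total mass of $\varpi$.

\emph{Case 1: $\bar\rho<A$.} Define
\begin{align*}
\alpha(\omega)^2=\big\langle\nu,\rho\big(J(\omega\sigma)^2+J'(\omega\sigma)^2\big)\big\rangle.
\end{align*}
Since $\rho=\sigma^{2\lambda+1}$, the upper bound in \eqref{eq:bessel} and dominated convergence imply
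\begin{align*}
\omega^{2\lambda+1}\alpha(\omega)^2\le C\Big\langle\nu,\frac{(\omega\sigma)^{2\lambda+1}}{(1+\omega\sigma)^{2\lambda+2}}\Big\rangle\to0\qquad\text{as $\omega\to\infty$}.
\end{align*}
By the Cauchy-Schwarz inequality, $\bar\eta$, $\avg\nu q$ and $\avg\nu{\rho G}$ are $\bigo(\alpha)$, and $\avg\nu{G\eta^*}$ is $\bigo(\alpha^2)$. From \eqref{eq:rel1} it follows that $\avg\varpi{\eta_u}=\bigo(\alpha)$, and thus $\bar Q=\bigo(\alpha)$. Now \eqref{eq:rel2} yields
\begin{align*}
\omega^{2\lambda+2}J(\omega A^\theta)^2\,|\varpi|\le C\omega^{2\lambda+1}\alpha(\omega)^2\to0.
\end{align*}
By the lower bound in \eqref{eq:bessel}, this forces $\varpi=0$. So \eqref{eq:commutator} is the classical commutator relation.

To apply Theorem~\ref{thm:classical}, we check that $\nu$ has bounded support away from vacuum. Let $(\rho_1,u_1)$ and $(\rho_2,u_2)$ be points of the support with $\rho_1,\rho_2>0$. Choose non-negative $\psi_i\in C_c^\infty(u_i-1,u_i+1)$ with $\psi_i(u_i)>0$, so that $\bar\eta_i>0$. With $c=1+(1+\theta)A^\theta$, the function $\eta_i$ vanishes for $|u-u_i|>c$, and $|q_i-u_i\eta_i|\le c\eta_i$. If $|u_1-u_2|>2c$, then the left-hand side of \eqref{eq:commutator} is zero, while the right-hand side has modulus at least $(|u_1-u_2|-2c)\bar\eta_1\bar\eta_2>0$. Hence $|u_1-u_2|\le2c$. After moving the vacuum part of $\nu$ to $(0,0)$, Theorem~\ref{thm:classical} applies.

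\emph{Case 2: $\bar\rho=A$.} Here $\nu$ is concentrated on $\{\rho=A\}$. With $\bar u=\bar m/A$, relation \eqref{eq:rel1} becomes
\begin{align*}
J(\omega A^\theta)\,\big\langle\nu,(u-\bar u)\mathrm e^{i\omega u}\big\rangle=0.
\end{align*}
The zeros of $J$ are isolated, so the Fourier transform of the real measure $(u-\bar u)\nu$ vanishes. Thus $\nu$ is the Dirac mass at $(A,\bar u)$. Then \eqref{eq:rel2} reduces to $\avg\varpi{1-\cos\omega(u-\bar u)}=0$ for a dense set of $\omega>0$, and $\varpi$ is concentrated at the same point.
\end{proof}
Consequently, $\nu_{t,x}$ is a.e.\ the Dirac mass at a point $(\rho(t,x),u(t,x))$, where $u=0$ in vacuum. The convergence in \eqref{eq:young} is therefore strong in $L^1$. Since $\sqrt\rho u$ is a continuous function of $(\rho,\rho^{1/3}u)$ that vanishes in vacuum, and $\sqrt{\rho_j}u_j$ is bounded in $L^3$, we also obtain the $L^2$ convergence claimed in Theorem~\ref{thm:conv}. Together with \eqref{eq:energy} and Proposition~\ref{prp:cubic}, this establishes part (1) of Definition~\ref{dfn:weak} and parts (1) and (2) of Definition~\ref{dfn:entropy}.

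\subsection{Weak formulation}
\begin{prp}
\label{prp:weak}
The limit satisfies the entropy inequalities \eqref{eq:entropy}.
\end{prp}
\begin{proof}
Suppose first that $\psi\in\Psi$ is convex with bounded derivative, and choose $T$ beyond the support of $\varphi$. Multiply \eqref{eq:balance} by $\varphi_k=\varphi(n\tau,x_k)$ and sum by parts. There are no boundary terms: either $\varphi_0=\varphi_K=0$, or $\psi$ is even and then $F_0=F_K=0$. Thus
\begin{align*}
\delta\sum_k\varphi_k^0S_k^0+\sum_{n,k}\Big[\delta(S_k-\Delta S_k)\Delta\varphi_k+\tau F_{k-1}(\varphi_k-\varphi_{k-1})+\varphi_kR_k\Big]=0.
\end{align*}
We have $\Delta\varphi_k=\tau(\varphi_t+u_k\varphi_x)(n\tau,x_k)+\bigo(\tau^{3/2})$ and $|\Delta\varphi_k|\le C\tau L$. The term with $\Delta S_k$ is $\bigo(\tau^{1/4})$ by \eqref{eq:DeltaS}. Use \eqref{eq:flux} for the flux, and Proposition~\ref{prp:balance} with $D_k\ge0$ for $R_k$. It follows that
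\begin{align*}
\int_I\eta(\rho_j^0,u_j^0)\varphi(0,\cdot)\dd x+\iint\Big[\eta_j\varphi_t+Q_j\varphi_x+\big(\pi_j\Sigma(t,x,u_j)-V_x\eta_u(\rho_j,u_j)\big)\varphi\Big]\dd x\dd t\ge-o(1).
\end{align*}
Pass to the limit by means of \eqref{eq:data}, \eqref{eq:young} and the convergence to $\varpi$. This gives \eqref{eq:entropy}.

A general $\psi$ is the limit in $C^2_{\mathrm{loc}}$ of convex functions whose second derivatives are smooth, compactly supported and uniformly bounded; they can be taken even if $\psi$ is. The integrands in \eqref{eq:entropy} are dominated by $C\rho(1+|u|^3)$, $C(1+|v|)$ and $C\rho^0(1+(u^0)^2)$, respectively. So the inequality carries over.
\end{proof}
\begin{prp}
\label{prp:exclusion}
The limit satisfies the exclusion relation \eqref{eq:exclusion}.
\end{prp}
\begin{proof}
Given $c>0$, choose a bounded non-decreasing $\psi_1\in\Psi$ with $\psi_1'=1$ on $[-c-\Amax^\theta,c+\Amax^\theta]$. Then $\eta_{1,u}(A,v)\ge0$, and $\eta_{1,u}(A,v)=A$ for $|v|\le c$. Apply \eqref{eq:interaction} with $\psi_2=1$ and with $\varphi\ge0$ equal to one on $\mathcal K$. Since $\zeta_r*\rho_j$ converges uniformly on the support of $\varphi$, we can let $j\to\infty$:
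\begin{align*}
\int\varphi\,\eta_{1,u}(A,v)\,(A-\zeta_r*\rho)\dd\varpi=\iint\varphi\big[\rho u(\eta_1-\zeta_r*\eta_1)-q_1(\rho-\zeta_r*\rho)\big]\dd x\dd t+\bigo(r).
\end{align*}
The right-hand side tends to zero as $r\downarrow0$. On the left, $A-\zeta_r*\rho=\zeta_r*(A-\rho)+\bigo(r)$, and $0\le\zeta_r*(A-\rho)\le\Amax$. Therefore
\begin{align*}
\limsup_{r\downarrow0}\int_{\mathcal K}\zeta_r*(A-\rho)\dd\pi\le\Amax\,\varpi\big(\mathcal K\times\{|v|>c\}\big).
\end{align*}
Let $c\to\infty$. As $\zeta$ is bounded away from zero near the origin, \eqref{eq:exclusion} follows.
\end{proof}
This completes the proof of Theorem~\ref{thm:conv}.
\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to find discretizations that satisfy \eqref{eq:data} and \eqref{eq:cfl}. Choose $\tilde u_j\in C_c^1(a,b)$ with $\int_I\rho^0|\tilde u_j-u^0|^2\dd x\to0$, and put
\begin{align*}
\tilde\rho_j=(1-s_j)\rho^0+s_j\frac{M}{Y(0,b)}A(0,\cdot),
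\end{align*}
where $s_j\downarrow0$ so fast that $s_j\max\tilde u_j^2\to0$. Then $\tilde\rho_j$ has mass $M$, lies below $A(0,\cdot)$, and has a positive lower bound $c_j\le\Amin$. The pairs $(\tilde\rho_j,\tilde u_j)$ converge in the sense of \eqref{eq:data}.

Next pick $\tau_j\to0$ with $\tau_j\max|\tilde u_j'|\le1$. For given $\delta_j$, define the nodes by $\int_a^{x_k^0}\tilde\rho_j\dd x=k\delta_j$, and let $u_k^0=\tilde u_j(x_k^0)$. This state is admissible, with $\tau_jw_k^0\le\ell_k^0\le\delta_j/c_j$. Take $\delta_j$ so small that \eqref{eq:data} holds for the interpolants, and that $3^{1/\tau_j^2}\delta_j\le c_j\tau_j^2$. By Proposition~\ref{prp:min}, $\ell_k^n\le\tau_j^2$ whenever $n\tau_j\le1/\tau_j$. So \eqref{eq:cfl} holds, and Theorem~\ref{thm:conv} provides the solution.
\end{proof}

\end{document}
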